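\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{mydef}{Definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\op}{\mathrm{op}}

\begin{document}

\title[The multi-component derivative NLS equation]{Global solutions and blow-up for the multi-component derivative NLS equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the vector and matrix derivative NLS equations are globally well-posed for initial data of any size, in the scaling-critical space $L^2$ on the line and in $H^2$ on the circle. The proof combines two triangular transformations of the spectral problem, adapted to small and to large values of the spectral parameter, at a single value of this parameter. The first acts on the high frequencies of the potential and the second on the low frequencies. When the coupling constants of the vector equation have different signs, we exhibit a Schwartz solution which blows up in finite time.
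\end{abstract}

\maketitle

\section{Introduction}

The derivative nonlinear Schr\"odinger (NLS) equation is a model for Alfv\'en waves in a plasma, whose integrability was found by Kaup and Newell in 1978 \cite{KN}. A two-component version was introduced a year later by Morris and Dodd \cite{MD}, and systems of the same type describe short pulses in birefringent fibers \cite{HW}. With $N$ components and coupling constants $s_1,\dots,s_N\in\{+1,-1\}$, the system reads
\begin{equation}\label{vector}
 i\partial_t q_j+\partial_x^2 q_j+i\partial_x\Big[\Big(\sum_{l=1}^N s_l|q_l|^2\Big)q_j\Big]=0,\qquad j=1,\dots,N.
\end{equation}
The reflection $x\mapsto -x$ reverses all signs. If the signs agree, \eqref{vector} is therefore the case $d_1=N$, $d_2=1$ of the matrix equation
\begin{equation}\label{dnls}
 iq_t+q_{xx}+i(qq^*q)_x=0,\qquad q(x,t)\in\C^{d_1\times d_2},
\end{equation}
which belongs to the integrable families of Fordy \cite{F} and of Tsuchida and Wadati \cite{TW}. Equation \eqref{dnls} is equivalent to $L_t-A_x+[L,A]=0$ for the block matrices
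\begin{equation}\label{lax}
 L=-i\lambda^2\sigma+\lambda Q,\qquad
 A=-2i\lambda^4\sigma+2\lambda^3Q-i\lambda^2\sigma Q^2+\lambda(i\sigma Q_x+Q^3),
\end{equation}
where
\[
 \sigma=\begin{pmatrix} I_{d_1}&0\\0&-I_{d_2}\end{pmatrix},\qquad
 Q=\begin{pmatrix}0&q\\-q^*&0\end{pmatrix}.
\]
The mass $\|q\|_{L^2}^2$ is conserved. On the line it is also invariant under the scaling symmetry $q\mapsto \mu^{1/2}q(\mu x,\mu^2t)$. For this reason the polynomial conserved quantities control Sobolev norms only if the mass is small.

For the scalar equation, global existence was proved for mass below $2\pi$ by Hayashi and Ozawa \cite{HO} and for mass below $4\pi$ by Wu \cite{Wu}. Large data in weighted spaces were treated by inverse scattering, under spectral assumptions in \cite{PSh} and without them in \cite{JLPS}. Bahouri and Perelman \cite{BP} solved the problem for all data in $H^{1/2}(\R)$, and they have recently treated the circle \cite{BP2}. Killip, Ntekoume, and Vi\c{s}an \cite{KNV} isolated the role of equicontinuity of the orbits in $L^2$, which was proved for large data on the line by Harrop-Griffiths, Killip, and Vi\c{s}an \cite{HKV}. These works led to the following result.

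\begin{thm}\cite{HKNV}\label{thm-scalar}
If $d_1=d_2=1$, the solution map of \eqref{dnls} extends from the Schwartz class to a continuous map $\R\times L^2(\R)\to L^2(\R)$.
\end{thm}

The scalar theory uses an abelian gauge transformation and the structure of the $2\times2$ spectral problem. For several components, many explicit solutions are available \cite{LL,Mat}. To our knowledge, however, it has remained open whether large solutions are global, even for two components and Schwartz data. The purpose of this paper is to settle this question.

Our transformations resemble those of Pelinovsky and Saalmann \cite{PS}. In their study of the massive Thirring model, the spectral problem is conjugated by one triangular matrix near $\lambda=0$ and by another near $\lambda=\infty$. We observe that a given value of $\lambda$ is small for the frequencies of $q$ above $|\lambda|^2$ and large for the frequencies below $|\lambda|^2$. Two such transformations can thus be applied at once, each to its own part of the potential. The resulting problem is perturbative whenever $q$ has little mass at frequencies comparable to $|\lambda|^2$, however large the total mass may be.

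Let $\Omega$ be either $\R$ or $\T=\R/\mathbb{Z}$, and let $\Sch(\Omega)$ be the Schwartz class or $C^\infty(\T)$ respectively. A \emph{smooth solution} on a time interval $I$ is a solution in $C^\infty(I,\Sch(\Omega))$. We write $|\cdot|$ for the Hilbert--Schmidt norm of a matrix, which is used in all function spaces, and $|\cdot|_{\op}$ for the operator norm. Constants may depend on $d_1$ and $d_2$. The mass at frequencies above $\kappa$ is measured by
\begin{equation}\label{beta}
 \beta_\kappa(q):=\int\frac{\xi^2}{\xi^2+4\kappa^2}|\hat q(\xi)|^2d\xi ,
\end{equation}
where the Fourier transform is unitary and the integral is a sum over $2\pi\mathbb{Z}$ if $\Omega=\T$. A bounded subset of $L^2(\Omega)$ is called \emph{equicontinuous} if $\beta_\kappa\to0$ uniformly on it as $\kappa\to\infty$. Precompact subsets of $L^2$ and bounded subsets of $H^1$ have this property. Our main result is the following.

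\begin{thm}\label{thm-main}
Let $d_1,d_2\ge1$.
\begin{enumerate}
\item[(a)] For every $q_0\in\Sch(\Omega)$, equation \eqref{dnls} has a unique smooth solution $q(t)=\Phi_tq_0$ with $q(0)=q_0$, defined for all $t\in\R$. If $\|q_0\|_{L^2}\le R$, then
\begin{equation}\label{main-est}
 \sup_{t}\beta_{K\kappa}(q(t))\le\beta_\kappa(q_0)+\frac{C(R)}{\log K},\qquad \kappa\ge1,\quad K\ge2.
\end{equation}
\item[(b)] Let $k$ be an integer, with $k\ge0$ if $\Omega=\R$ and $k\ge2$ if $\Omega=\T$. Then $(t,q_0)\mapsto\Phi_tq_0$ extends uniquely to a continuous map $\R\times H^k(\Omega)\to H^k(\Omega)$. The extension is a one-parameter group which preserves the mass, and $\sup_t\|\Phi_tq_0\|_{H^k}$ is bounded in terms of $\|q_0\|_{H^k}$.
\end{enumerate}
\end{thm}

No assumption is made on eigenvalues or spectral singularities, and part (b) needs no weights. For $k\ge1$ the extension solves \eqref{dnls} in the sense of distributions, since $H^1$ is an algebra. For $k=0$, well-posedness has the same meaning as in Theorem \ref{thm-scalar}. The proof does not use the scalar results. We have not found the explicit rate \eqref{main-est} in the literature, even for one component.

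Integrability alone does not prevent blow-up, as our second result shows.

\begin{thm}\label{thm-blowup}
Let $N=2$, $s_1=1$, $s_2=-1$, and
\begin{equation}\label{explicit}
 \chi_1(x,t)=\frac{3\,(e^{2x+it}-e^{-x+4it})}{\cosh 3x-\cos3t-3i\sin3t},\qquad \chi_2(x,t)=\chi_1(-x,t).
\end{equation}
Then $q_1=\frac12\partial_x(\chi_1+i\chi_2)$ and $q_2=\frac12\partial_x(\chi_1-i\chi_2)$ form a smooth solution of \eqref{vector} on the line for $-2\pi/3<t<0$. It satisfies $\|q(t)\|_{L^2}\ge c|t|^{-3/4}$ as $t\uparrow0$ for some $c>0$.
\end{thm}

Further components can be set to zero. Hence Theorems \ref{thm-main} and \ref{thm-blowup} show that \emph{all smooth solutions of \eqref{vector} on the line extend globally in time if and only if $s_1=\dots=s_N$.}

The material is arranged as follows. In Section \ref{sec-jost} we combine the two transformations and describe the Jost functions. Section \ref{sec-coef} studies the logarithm of the scattering coefficient and proves \eqref{main-est}. Global smooth solutions are obtained in Section \ref{sec-smooth}. Section \ref{sec-rough} extends the flow to rough data through a uniqueness theorem for the inverse problem. Theorem \ref{thm-blowup} is proved in Section \ref{sec-blowup}, and Section \ref{sec-concl} lists some remaining questions.

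\section{Jost functions}\label{sec-jost}

We fix $R\ge1$ and consider potentials with $\|q\|_{L^2(\Omega)}\le R$. Functions on $\T$ are identified with periodic functions on $\R$. With $z:=\lambda^2$, the spectral problem $\psi_x=L\psi$ for $\psi=(\psi_1,\psi_2)\in\C^{d_1}\oplus\C^{d_2}$ is
\begin{equation}\label{spec}
 \partial_x\psi_1=-iz\psi_1+\lambda q\psi_2,\qquad \partial_x\psi_2=iz\psi_2-\lambda q^*\psi_1 .
\end{equation}
Its fundamental matrix, normalized to $I$ at $x=0$, is denoted by $Y_q(x;\lambda)$.

\subsection{Transformations for small and large $\lambda$}

Let $m$ be a function with values in $\C^{d_2\times d_1}$. The triangular substitution $\tilde\psi=(\psi_1,\psi_2-m\psi_1)$ turns \eqref{spec} into
\begin{equation}\label{transformed}
 \tilde\psi_x=\begin{pmatrix}-iz+\lambda qm&\lambda q\\-\mathcal{R}(m)&iz-\lambda mq\end{pmatrix}\tilde\psi,\qquad
 \mathcal{R}(m):=m_x-2izm+\lambda q^*+\lambda mqm .
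\end{equation}
Suppose that $q=u_x+v$. The choice $m=-\lambda u^*$ removes $\lambda u_x^*$ from $\mathcal{R}(m)$, and it is small for small $\lambda$. The choice $m=(2i\lambda)^{-1}v^*$ removes $\lambda v^*$, and it is small for large $\lambda$. These are the counterparts of the two transformations in \cite{PS}. Their combined size for $|z|=\kappa$ is measured by
\begin{equation}\label{delta}
 \delta_\kappa(q):=\inf\left\{\kappa^{1/2}\|u\|_{L^\infty}+\kappa^{-1/2}\|v\|_{L^\infty}:\ q=u_x+v,\ \ u,v\in L^\infty(\Omega)\right\}.
\end{equation}
This quantity is small at most scales.

\begin{lem}\label{lem-delta}
There is a constant $C$ such that
\begin{equation}\label{square-sum}
 \sum_{j\ge0}\delta_{2^j\kappa}(q)^2\le C\|q\|_{L^2}^2,\qquad \kappa\ge1 .
\end{equation}
Moreover, $\delta_\kappa\to0$ as $\kappa\to\infty$, uniformly on every equicontinuous set.
\end{lem}

\begin{proof}
Let $\Pi_0$ be the Fourier projection to $|\xi|\le\kappa$, and let $\Pi_l$ for $l\ge1$ be the projection to $2^{l-1}\kappa<|\xi|\le2^l\kappa$. Choose $v=\sum_{l\le j}\Pi_lq$ and $u=\partial_x^{-1}\sum_{l>j}\Pi_lq$. The Cauchy--Schwarz inequality in $\xi$ gives
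\[
 \delta_{2^j\kappa}(q)\le C\sum_{l\ge0}2^{-|j-l|/2}\|\Pi_lq\|_{L^2},
\]
where $\kappa\ge1$ is used if $\Omega=\T$. Young's inequality yields \eqref{square-sum}. The same bound gives $\delta_{2^j\kappa}(q)\le C2^{-j/2}\|q\|_{L^2}+C\beta_\kappa(q)^{1/2}$. Fixing a large $j$ and letting $\kappa\to\infty$ proves the second claim.
\end{proof}

\subsection{Diagonalization of the spectral problem}

For $\kappa\ge1$ we define the union of four truncated sectors
\[
 \Sigma_\kappa:=\left\{\lambda\in\C:\ |\lambda|^2\ge\kappa,\ \ |\Imag\lambda^2|\ge\tfrac12|\lambda|^2\right\}.
\]
Let $\lambda\in\Sigma_1$. The operator $G_z:=(\partial_x-2iz)^{-1}$ is the convolution with a kernel which is supported on a half-line and bounded by $e^{-|z||x|}$. Hence
\begin{equation}\label{green}
 \|G_zf\|_{L^p}\le|z|^{-1}\|f\|_{L^p},\qquad \|G_zf\|_{L^\infty}\le2|z|^{-1/2}\|f\|_{L^2},
\end{equation}
where the second bound follows by cutting the half-line into intervals of length $|z|^{-1}\le1$. For bounded $m$, the equation $\mathcal{R}(m)=0$ is the first of the two integral equations
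\begin{equation}\label{riccati}
 m=-\lambda G_z(q^*+mqm),\qquad n=\lambda G_{-z}(q+nq^*n).
\end{equation}
The second one corresponds to the upper triangular substitution. If $q=u_x+v$, then the linear term in the first equation is
\[
 m_0:=-\lambda G_zq^*=-\lambda u^*-\lambda G_z(v^*+2izu^*).
\]
It follows from \eqref{green} that
\begin{equation}\label{m0}
 \|m_0\|_{L^\infty}\le3\delta_{|z|}(q),\qquad \|m_0\|_{L^2}\le|z|^{-1/2}R .
\end{equation}

\begin{lem}\label{lem-riccati}
Let $\lambda\in\Sigma_1$ and $\delta:=\delta_{|z|}(q)\le(48R)^{-1}$. Each equation in \eqref{riccati} has a unique solution in the closed ball of radius $(8R)^{-1}$ in $L^\infty(\Omega)$. The solution $m$ belongs to $H^1(\Omega)$ and satisfies
\begin{equation}\label{m-bounds}
 \|m\|_{L^\infty}\le4\delta,\qquad \|m-m_0\|_{L^2}\le16|z|^{-1/2}R\delta^2,\qquad \|\lambda qm\|_{L^1}\le2R^2 .
\end{equation}
The analogous statements hold for $n$.
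\end{lem}

\begin{proof}
By \eqref{green}, the map $m\mapsto\lambda G_z(mqm)$ has Lipschitz constant at most $1/2$ on the ball, and
\[
 \|\lambda G_z(mqm)\|_{L^\infty}\le2R\|m\|_{L^\infty}^2\le\tfrac14\|m\|_{L^\infty}.
\]
By \eqref{m0}, the norm of $m_0$ is at most half the radius. The contraction principle gives the solution and the first bound. The second bound follows from \eqref{green} with $p=2$, and the third from the second and \eqref{m0}. Finally, $\mathcal{R}(m)=0$ gives $m_x\in L^2$. The proof for $n$ is the same.
\end{proof}

Under the conditions of Lemma \ref{lem-riccati}, we set
\[
 W_q(x;\lambda):=\begin{pmatrix}I&n\\m&I\end{pmatrix},\qquad B:=\diag(\lambda qm,-\lambda q^*n).
\]
Then $|W_q-I|_{\op}\le1/8$, and \eqref{riccati} states that $\partial_xW_q=LW_q-W_q(-iz\sigma+B)$. Thus
\begin{equation}\label{diag}
 W_q(x;\lambda)e^{-izx\sigma}D(x;\lambda)\quad\text{solves \eqref{spec} if $D$ is block diagonal and } D_x=BD .
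\end{equation}
Let $\Omega=\R$, and let each block of $D$ be normalized to $I$ at some point of $[-\infty,+\infty]$. Then \eqref{m-bounds} and Gronwall's inequality give
\begin{equation}\label{D-bound}
 |D(x;\lambda)^{\pm1}|_{\op}\le e^{2R^2},\qquad x\in\R .
\end{equation}
By Lemma \ref{lem-delta}, the matrix $W_q$ is defined on all of $\Sigma_\kappa$ if $\kappa$ is large. One value of $\kappa$ serves for all potentials in an equicontinuous set.

\subsection{Jost functions on the line}

Let $q\in\Sch(\R)$, and let $e_1,e_2$ be the two block columns of the identity matrix. For $\Imag z\ge0$, the usual Volterra equations define unique matrix solutions $\varphi,\phi$ of \eqref{spec} with
\begin{equation}\label{jost}
 \lim_{x\to-\infty}e^{izx}\varphi(x;\lambda)=e_1,\qquad \lim_{x\to+\infty}e^{-izx}\phi(x;\lambda)=e_2 .
\end{equation}
The functions $e^{izx}\varphi$ and $e^{-izx}\phi$ are bounded in $x$ and depend continuously on $\lambda$ and on $q\in L^1$. For $\Imag z<0$ we define $\varphi,\phi$ by exchanging the two infinities in \eqref{jost}. Since $m,n\in H^1(\R)$ vanish at infinity, the matrix $[\varphi,\phi]$ has the form \eqref{diag}--\eqref{D-bound} whenever Lemma \ref{lem-riccati} applies.

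If $q$ is a smooth solution of \eqref{dnls}, then
\begin{equation}\label{jost-time}
 (\partial_t-A)\big([\varphi,\phi]e^{-2iz^2t\sigma}\big)=0 .
\end{equation}
Indeed, the left-hand side solves \eqref{spec} by the compatibility condition. Its normalized limits as in \eqref{jost} are zero because $A\to-2iz^2\sigma$ as $|x|\to\infty$.

\section{The scattering coefficient}\label{sec-coef}

Put $\lambda_\kappa:=\kappa^{1/2}e^{i\pi/4}$, which corresponds to $z=i\kappa$. If $\kappa\ge1$ and $\delta_\kappa(q)\le(48R)^{-1}$, we define
\begin{equation}\label{ell}
 \ell_\kappa(q):=\lambda_\kappa\int_\Omega\tr\big(q(x)m(x;\lambda_\kappa)\big)dx .
\end{equation}
By Plancherel's theorem, the contribution of $m_0$ to \eqref{ell} is $\int\kappa(\xi+2i\kappa)^{-1}|\hat q|^2d\xi$. Therefore \eqref{m-bounds} gives
\begin{equation}\label{ell-beta}
 \big|\,\|q\|_{L^2}^2+2\Imag\ell_\kappa(q)-\beta_\kappa(q)\big|\le32R^2\delta_\kappa(q)^2 .
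\end{equation}
We will see that $e^{\ell_\kappa}$ is conserved. This controls $\beta_\kappa$ only modulo $4\pi$, which is the obstruction familiar from the scalar case \cite{BP,HKV,KNV}. Continuity in time does not fix the branch of the logarithm, because $\delta_\kappa$ may be large at intermediate times. We fix it instead by continuation in $\lambda$ to the imaginary axis.

\subsection{Absence of eigenvalues on an arc}

Consider the half-open arc
\[
 \Gamma_\kappa:=\{\kappa^{1/2}e^{i\alpha}:\ \pi/4\le\alpha<\pi/2\},
\]
and set $J:=|\psi_1|^2-|\psi_2|^2$ for a vector solution $\psi$ of \eqref{spec}. The limit point $i\kappa^{1/2}$ of the arc lies on the continuous spectrum, so it is essential that the next lemma is uniform in $\alpha$.

\begin{lem}\label{lem-arc}
There is $\delta_0=\delta_0(R)\in(0,(48R)^{-1}]$ with the following property. If $\kappa\ge1$, $\delta_\kappa(q)\le\delta_0$, and $\lambda\in\Gamma_\kappa$, then every nonzero solution of \eqref{spec} satisfies $J(x_2)>J(x_1)$ whenever $x_2-x_1\ge\kappa^{-1}$.
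\end{lem}

\begin{proof}
Since $\Imag z=2\Real\lambda\,\Imag\lambda$, it follows from \eqref{spec} that
\begin{equation}\label{J}
 J_x=4\Real\lambda\,\big[\Imag\lambda\,|\psi|^2+\Real(\psi_1^*q\psi_2)\big].
\end{equation}
We have $\Real\lambda>0$. It suffices to show that the bracket has a positive integral over every interval $I$ of length between $\kappa^{-1}$ and $2\kappa^{-1}$.

On such an interval, $\int_I|L|_{\op}dx\le2+2R$. Normalize $\sup_I|\psi|=1$. Then $\int_I|\psi_x|dx\le2+2R$, and $|\psi|\ge e^{-2-2R}$ on $I$ by Gronwall's inequality. Hence
\[
 \Imag\lambda\int_I|\psi|^2dx\ge(2\kappa)^{-1/2}e^{-4-4R}.
\]
For the other term we write $q=u_x+v$ and integrate $u_x$ by parts:
\[
 \Big|\int_I\psi_1^*q\psi_2\,dx\Big|\le(6+4R)\|u\|_{L^\infty}+2\kappa^{-1}\|v\|_{L^\infty}.
\]
The infimum of the right-hand side is at most $(6+4R)\kappa^{-1/2}\delta_\kappa(q)$. It remains to choose $\delta_0$ with $(6+4R)\delta_0<2^{-1/2}e^{-4-4R}$.
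\end{proof}

\subsection{Conservation of the logarithm}

The following lemma makes no assumption on $\delta_\kappa$ between the two times.

\begin{lem}\label{lem-log}
Let $q$ be a smooth solution of \eqref{dnls} on an interval containing $t_0$ and $t_1$, with $\|q\|_{L^2}\le R$. If $\kappa\ge1$ and $\delta_\kappa(q(t_j))\le\delta_0$ for $j=0,1$, then $\ell_\kappa(q(t_0))=\ell_\kappa(q(t_1))$.
\end{lem}

\begin{proof}[Proof for $\Omega=\R$]
For $\Imag z\ge0$, define the scattering coefficient
\begin{equation}\label{a}
 a(\lambda;q):=\det[e^{izx}\varphi,e^{-izx}\phi]=\lim_{x\to+\infty}\det(e^{izx}\varphi_1),
\end{equation}
where $\varphi_1$ is the upper block of $\varphi$. We have $\tr L=-iz\tr\sigma$ and $\tr A=-2iz^2\tr\sigma$. By Liouville's formula and \eqref{jost-time}, the first determinant in \eqref{a} is independent of $x$ and $t$. It equals $1$ if $\lambda=0$ or $q=0$.

Let $p$ be $q(t_0)$ or $q(t_1)$, and let $s\in[0,1]$, so that $\delta_\kappa(sp)\le\delta_0$. If $\lambda\in i\R$, then $J$ is constant by \eqref{J}. Hence $\varphi_1^*\varphi_1=I+\varphi_2^*\varphi_2$ and $|a(\lambda;sp)|\ge1$. If $a(\lambda;sp)=0$ for some $\lambda\in\Gamma_\kappa$, then a nonzero solution of \eqref{spec} tends to zero at both infinities, which contradicts Lemma \ref{lem-arc}.

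Let $\Gamma$ be the path which runs from $0$ to $i\kappa^{1/2}$ along the imaginary axis and then to $\lambda_\kappa$ along $\Gamma_\kappa$. We have shown that the continuous function $a(\lambda;sp)$ has no zeros on $\Gamma\times[0,1]$. It therefore has a continuous logarithm there, which vanishes for $\lambda=0$ and for $s=0$.

By \eqref{diag} and \eqref{a}, $a(\lambda_\kappa;sp)=\exp\ell_\kappa(sp)$. The function $\ell_\kappa(sp)$ vanishes at $s=0$, and it is continuous in $s$ because the contraction in Lemma \ref{lem-riccati} is uniform. Thus it agrees with the above logarithm at $\lambda_\kappa$. Taking $s=1$, we conclude that $\ell_\kappa(p)$ is the increment of $\log a(\cdot\,;p)$ along $\Gamma$. This increment is the same at both times, since $a$ is conserved.
\end{proof}

On the circle, the segment of the imaginary axis is replaced by a rotation number, in the spirit of Johnson and Moser \cite{JM}.

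\begin{proof}[Proof for $\Omega=\T$]
Let $p$ be $q(t_0)$ or $q(t_1)$, and let $\lambda\in\Gamma_\kappa$. By Lemma \ref{lem-arc}, $J(x+1)>J(x)$ for every nonzero solution. Hence the monodromy matrix $Y_p(1;\lambda)$ has no eigenvalue of modulus one. Solutions in its unstable subspace decay at $-\infty$, so they have $J>0$ everywhere. Solutions in the stable subspace have $J<0$ everywhere. The two dimensions are thus at most $d_1$ and $d_2$, and so they equal $d_1$ and $d_2$.

Consequently the unstable solutions form a graph $\psi_2=m(x;\lambda)\psi_1$. The function $m$ is periodic in $x$, continuous in $\lambda$, and satisfies $|m|_{\op}<1$ and $\mathcal{R}(m)=0$. At $\lambda_\kappa$ it is the function of Lemma \ref{lem-riccati}. Indeed, the graph of the latter is invariant under the monodromy and $J$ is positive on it, so it contains no stable eigenvector.

Set $\ell(\lambda;p):=\lambda\int_0^1\tr(pm)dx$. By \eqref{transformed}, $\exp(\ell(\lambda;p)-izd_1)$ is the product of the unstable eigenvalues. The monodromy matrices at $t_0$ and $t_1$ are conjugate, because $A$ is periodic. By continuity in $\lambda$, there is one integer $\nu$ such that
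\begin{equation}\label{nu}
 \ell(\lambda;q(t_1))-\ell(\lambda;q(t_0))=2\pi i\nu,\qquad\lambda\in\Gamma_\kappa .
\end{equation}
We must show that $\nu=0$.

Let $\lambda\to\lambda_*:=i\kappa^{1/2}$. By the Arzel\`a--Ascoli theorem, along a subsequence the functions $m$ at time $t_j$ converge uniformly to periodic solutions $m^{(j)}$ of $\mathcal{R}(m)=0$ at $\lambda_*$. They take values in the ball $\mathcal{B}:=\{w\in\C^{d_2\times d_1}:|w|_{\op}\le1\}$. With
\[
 \rho_j:=\kappa d_1+\Imag\Big(\lambda_*\int_0^1\tr(q(t_j)m^{(j)})dx\Big),
\]
relation \eqref{nu} gives $\rho_1-\rho_0=2\pi\nu$.

At $\lambda=\lambda_*$ both matrices in \eqref{lax} satisfy $X^*\sigma+\sigma X=0$. Hence the joint solution of $\Psi_x=L\Psi$, $\Psi_t=A\Psi$, $\Psi(0,t_0)=I$ takes values in the group $U(d_1,d_2)$. This group permutes the graphs of the elements of $\mathcal{B}$, since these are exactly the $d_1$-dimensional subspaces on which $J\ge0$. The identity $\Psi_{11}\Psi_{11}^*-\Psi_{12}\Psi_{12}^*=I$ shows that $\Psi_{11}$ is invertible and $|\Psi_{11}^{-1}\Psi_{12}|_{\op}<1$. We can therefore choose a continuous branch
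\[
 \theta(x,t,w):=\arg\det(\Psi_{11}+\Psi_{12}w),\qquad w\in\mathcal{B},
\]
and it satisfies $|\theta(x,t,w)-\theta(x,t,0)|\le\pi d_1/2$. Moreover, $\theta_t=\Imag\tr(A_{11}+A_{12}\tilde w)$, where $\tilde w\in\mathcal{B}$ describes the image under $\Psi$ of the graph of $w$. So $\theta_t$ is bounded uniformly in $x$ for $t$ between $t_0$ and $t_1$. It follows that
\begin{equation}\label{theta}
 \sup_{x\in\R}|\theta(x,t_1,w_1)-\theta(x,t_0,w_0)|<\infty\qquad\text{for all } w_0,w_1\in\mathcal{B}.
\end{equation}
Choose $w_j$ so that $\Psi(0,t_j)$ maps its graph to the graph of $m^{(j)}(0)$. By \eqref{transformed}, $\theta(x,t_j,w_j)$ increases by $\rho_j$ over each period. Then \eqref{theta} forces $\rho_0=\rho_1$, that is, $\nu=0$.
\end{proof}

\subsection{Estimate of the high frequencies}

A suitable scale is now selected by the pigeonhole principle, a device also used in \cite{HKV}.

\begin{lem}\label{lem-equi}
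Every smooth solution satisfies \eqref{main-est} on its interval of existence. In particular, the values of all smooth solutions which start in a given equicontinuous set form an equicontinuous set.
\end{lem}

\begin{proof}
Fix $t$. By \eqref{square-sum}, there is $\kappa'=2^j\kappa\in[\kappa,K\kappa]$ such that
\[
 \delta_{\kappa'}(q_0)^2+\delta_{\kappa'}(q(t))^2\le\frac{CR^2}{\log K}.
\]
If the right-hand side exceeds $\delta_0^2$, then $\log K$ is bounded in terms of $R$, and \eqref{main-est} follows from $\beta_{K\kappa}\le R^2$. Otherwise Lemma \ref{lem-log} applies at the scale $\kappa'$. Using \eqref{ell-beta}, conservation of mass, and the monotonicity of $\beta_\kappa$ in $\kappa$, we obtain
\[
 \beta_{K\kappa}(q(t))\le\beta_{\kappa'}(q(t))\le\beta_{\kappa'}(q_0)+\frac{32CR^4}{\log K}\le\beta_\kappa(q_0)+\frac{32CR^4}{\log K}.
\]
The last assertion follows by taking $K=\kappa\to\infty$.
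\end{proof}

\section{Global smooth solutions}\label{sec-smooth}

\subsection{Local existence}

The nonlinearity $\mathcal{N}(q)=qq^*q$ is the gradient of $\frac14\tr(q^*qq^*q)$ for the real inner product $\Real\tr(p^*q)$. Its derivative $\mathcal{N}'(q)$ is therefore symmetric. Equation \eqref{dnls} takes the form $q_t+\mathcal{N}'(q)q_x=iq_{xx}$, and the classical energy method \cite{Kato,TF} applies.

\begin{lem}\label{lem-local}
Every $q_0\in\Sch(\Omega)$ generates a unique maximal smooth solution, which continues as long as its $H^2$ norm stays bounded. Any two smooth solutions satisfy
\begin{equation}\label{difference}
 \Big|\frac{d}{dt}\|q-p\|_{L^2}^2\Big|\le C\big(\|q\|_{H^2}^2+\|p\|_{H^2}^2\big)\|q-p\|_{L^2}^2 .
\end{equation}
\end{lem}

\begin{proof}
By the symmetry $q(x,t)\mapsto\overline{q(-x,-t)}$ we may take $t\ge0$. Replace $iq_{xx}$ by $(i+\varepsilon)q_{xx}$ with $0<\varepsilon\le1$. The resulting semilinear parabolic system has a solution in $\Sch(\Omega)$ as long as the $H^2$ norm is bounded.

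Apply $\partial_x^k$ to the equation and pair with $\partial_x^kq$. The term containing $\mathcal{N}'(q)\partial_x^{k+1}q$ is integrated by parts using the symmetry of $\mathcal{N}'$, and the remaining nonlinear terms are bounded by Moser's inequalities. Uniformly in $\varepsilon$,
\[
 \frac{d}{dt}\|q\|_{H^k}^2\le C_k\|q\|_{H^2}^2\|q\|_{H^k}^2,\qquad k\ge2 .
\]
On the line, with $\langle x\rangle=(1+x^2)^{1/2}$ and $l\ge1$, we also have
\[
 \frac{d}{dt}\|\langle x\rangle^lq\|_{L^2}^2\le C_l(1+\|q\|_{H^2}^2)\|\langle x\rangle^lq\|_{L^2}^2+C_l\|\langle x\rangle^{l-1}q_x\|_{L^2}^2 .
\]
By interpolation, the last norm is at most $C_l(\|\langle x\rangle^lq\|_{L^2}+\|q\|_{H^l})$. Thus all seminorms of $\Sch(\Omega)$ are bounded uniformly in $\varepsilon$ on a time interval which depends only on $\|q_0\|_{H^2}$. Compactness gives a smooth solution as $\varepsilon\to0$, together with the continuation criterion.

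Finally, $\mathcal{N}(q)-\mathcal{N}(p)$ is the symmetric operator $\int_0^1\mathcal{N}'(p+s(q-p))ds$ applied to $q-p$. One integration by parts gives \eqref{difference}, and uniqueness follows.
\end{proof}

\subsection{Conserved quantities}

The equation $\mathcal{R}(m)=0$ has the formal solution $m=\lambda^{-1}\sum_{j\ge0}(2iz)^{-j}w_j$, where
\begin{equation}\label{recursion}
 w_0=\frac{q^*}{2i},\qquad w_{j+1}=\partial_xw_j+\sum_{l=0}^jw_lqw_{j-l}.
\end{equation}
Let $q\in\Sch(\Omega)$, $\lambda=\lambda_\kappa$, and $\kappa\to\infty$. The partial sum $\tilde m$ over $j\le M$ tends to zero in $L^\infty$ and satisfies $\|\mathcal{R}(\tilde m)\|_{L^\infty}=O(\kappa^{-M-1/2})$. By \eqref{green} and the contraction property, $\|m-\tilde m\|_{L^\infty}=O(\kappa^{-M-3/2})$. Hence
\[
 \ell_\kappa(q)=\sum_{j=0}^M(-2\kappa)^{-j}\int_\Omega\tr(qw_j)dx+O(\kappa^{-M-1}).
\]
By Lemmas \ref{lem-delta} and \ref{lem-log}, every coefficient is conserved by smooth solutions. For $k\ge1$ we obtain the conserved quantity
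\begin{equation}\label{energy}
 E_k(q):=(-1)^k\Real\Big(2i\int_\Omega\tr(qw_{2k})dx\Big)=\|\partial_x^kq\|_{L^2}^2+P_k(q).
\end{equation}
By induction in \eqref{recursion}, $P_k$ is a linear combination of integrals of monomials in the entries of $q$ and $\bar q$. Each has $2r+2$ factors and $2k-r$ derivatives in total, where $1\le r\le2k$. After integration by parts, one factor carries at most $k$ derivatives and every other factor at most $k-1$. In this form $P_k$ is defined on $H^k$.

\begin{lem}\label{lem-energy}
Let $k\ge1$.
\begin{enumerate}
\item[(i)] If $p_j$ is bounded in $H^k$ and $p_j\to p$ in $L^2$, then $P_k(p_j)\to P_k(p)$.
\item[(ii)] The $H^k$ norm of a smooth solution is bounded in terms of $\|q_0\|_{H^k}$ on its whole interval of existence.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), the factors with at most $k-1$ derivatives converge in $L^2\cap L^\infty$, and the remaining factor converges weakly in $L^2$.

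For (ii), let $\mathcal{Q}$ be the set of all values of all smooth solutions which start in a fixed ball of $H^k$. Then $E_k$ is bounded on $\mathcal{Q}$, and $\mathcal{Q}$ is equicontinuous by Lemma \ref{lem-equi}. In each monomial we estimate the factor of highest order and one more factor in $L^2$, and the other $2r$ factors in $L^\infty$. We then use
\[
 \|\partial_x^jq\|_{L^2}\le C\|q\|_{L^2}^{1-j/k}\|q\|_{H^k}^{j/k},\qquad
 \|\partial_x^jq\|_{L^\infty}\le C\|q\|_{L^2}^{1-\vartheta}\|q\|_{H^k}^{\vartheta},\quad\vartheta=\frac{j+1/2}{k}.
\]
The exponents of $\|q\|_{H^k}$ add up to $(2k-r+r)/k=2$.

In the $L^\infty$ factors we have $0<\vartheta<1$, and the bound can be improved. Given $\varepsilon>0$, split $q\in\mathcal{Q}$ at a fixed frequency above which its $L^2$ norm is at most $\varepsilon$. This gives
\[
 \|\partial_x^jq\|_{L^\infty}\le C_\varepsilon+C\varepsilon^{1-\vartheta}\|q\|_{H^k}^{\vartheta}.
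\]
Since $r\ge1$, it follows that $P_k(q)=o(\|q\|_{H^k}^2)$ along any sequence in $\mathcal{Q}$ with $\|q\|_{H^k}\to\infty$. By \eqref{energy}, no such sequence exists.
\end{proof}

Lemmas \ref{lem-local} and \ref{lem-energy} with $k=2$ show that smooth solutions are global. Together with Lemma \ref{lem-equi}, this proves Theorem \ref{thm-main}(a).

\section{The inverse problem and rough solutions}\label{sec-rough}

Let $\Omega=\R$ until further notice. We characterize the solution at time $t$ by a property of the matrix $W_q(0;\lambda)$ which survives weak limits. The off-diagonal blocks of this matrix are the Weyl functions of the two half-lines. Weyl functions were used to construct the KdV flow by Kotani \cite{Kot}, and the Phragm\'en--Lindel\"of argument below follows Bennewitz's proof of the Borg--Marchenko theorem \cite{Ben}. As in \cite{PS}, both $\lambda=\infty$ and $\lambda=0$ enter the reconstruction. Bounds at infinity show that certain entire functions are constant, and the origin determines the constants.

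\subsection{Uniqueness for the inverse problem}

Let $\mathcal{E}$ be the algebra of entire matrix functions $F$ with $|F(\lambda)|_{\op}\le Ce^{C|\lambda|^4}$ for some $C=C(F)$.

\begin{lem}\label{lem-PL}
If $F\in\mathcal{E}$ satisfies $|F(\lambda)|_{\op}\le be^{\tau|\lambda|^4}$ on $\Sigma_\kappa$ with $\tau\ge0$, then
\[
 |F(\lambda)|_{\op}\le b\,e^{3\tau\kappa^2+2\tau|\lambda|^4},\qquad\lambda\in\C .
\]
In particular, $F$ is constant if it is bounded on $\Sigma_\kappa$.
\end{lem}

\begin{proof}
The complement of $\Sigma_\kappa$ is the union of the disk $|\lambda|^2<\kappa$ and four sectors of opening $\pi/6$, on which $\Real\lambda^4\ge\frac12|\lambda|^4$. Hence $e^{-2\tau\lambda^4}F$ is bounded by $be^{3\tau\kappa^2}$ on the boundary of this complement. Its order is at most $4<6$, so it is bounded in each sector by the Phragm\'en--Lindel\"of theorem. The maximum principle for bounded analytic functions extends the boundary estimate to the whole complement. The last claim is Liouville's theorem.
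\end{proof}

\begin{mydef}\label{def-link}
Let $p,q\in L^2(\R)$ and $t\in\R$. We write $q\xrightarrow{t}p$ if there are $\kappa\ge1$ and a function $U$ with $U^{\pm1}\in\mathcal{E}$ and $U(0)=I$ such that
\begin{equation}\label{link}
 U(\lambda)=W_p(0;\lambda)\,e^{-2i\lambda^4t\sigma}D(\lambda)\,W_q(0;\lambda)^{-1},\qquad\lambda\in\Sigma_\kappa,
\end{equation}
where $D$ is block diagonal and $D^{\pm1}$ are bounded on $\Sigma_\kappa$.
\end{mydef}

Inverting $U$ shows that $q\xrightarrow{t}p$ implies $p\xrightarrow{-t}q$.

\begin{lem}\label{lem-unique}
If $q\xrightarrow{t}p$ and $q\xrightarrow{t}\tilde p$, then $p=\tilde p$.
\end{lem}

\begin{proof}
Block diagonal matrices commute with $\sigma$. For large $\kappa$, the two relations \eqref{link} therefore give
\[
 U\tilde U^{-1}=W_p(0;\lambda)D\tilde D^{-1}W_{\tilde p}(0;\lambda)^{-1}\qquad\text{on }\Sigma_\kappa .
\]
This function is bounded on $\Sigma_\kappa$, so it is constant by Lemma \ref{lem-PL}. Its value at $\lambda=0$ is $I$. Thus $W_p(0;\lambda)D=W_{\tilde p}(0;\lambda)\tilde D$. The diagonal blocks give $D=\tilde D$, and hence $W_p(0;\lambda)=W_{\tilde p}(0;\lambda)$.

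Now fix $x\in\R$. By Gronwall's inequality, $Y_p(x;\cdot)^{\pm1}\in\mathcal{E}$, and $Y_p(x;0)=I$. By \eqref{diag},
\[
 Y_p(x;\lambda)=W_p(x;\lambda)e^{-izx\sigma}D_p(x;\lambda)W_p(0;\lambda)^{-1},\qquad\lambda\in\Sigma_\kappa,
\]
where $D_p$ is normalized at $x=0$ and satisfies \eqref{D-bound}. The same holds for $\tilde p$. Therefore $Y_pY_{\tilde p}^{-1}=W_pD_pD_{\tilde p}^{-1}W_{\tilde p}^{-1}$ is bounded on $\Sigma_\kappa$, and Lemma \ref{lem-PL} gives $Y_p=Y_{\tilde p}$. The potential is recovered at the origin from
\[
 \partial_\lambda Y_p(x;0)=\int_0^x\begin{pmatrix}0&p\\-p^*&0\end{pmatrix}dy ,
\]
so $p=\tilde p$.
\end{proof}

\subsection{Time evolution of the Weyl functions}

The next lemma supplies the existence counterpart of Lemma \ref{lem-unique}.

\begin{lem}\label{lem-exist}
Let $q_j\in\Sch(\R)$, $q_j\to q$ in $L^2$, and $t_j\to t$. If $p_j:=\Phi_{t_j}q_j$ converges weakly in $L^2$ to $p$, then $q\xrightarrow{t}p$.
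\end{lem}

\begin{proof}
By Lemma \ref{lem-equi}, the functions $q_j,p_j,q,p$ form an equicontinuous set, contained in a ball of some radius $R\ge1$. By Lemma \ref{lem-delta}, there is one $\kappa$ such that Lemma \ref{lem-riccati} applies to all of them on $\Sigma_\kappa$.

Let $U_j(\lambda)$ be the fundamental matrix, from time $0$ to time $t_j$, of the equation $\psi_t=A\psi$ at $x=0$ for the solution with initial value $q_j$. The matrix $A$ is a polynomial of degree four in $\lambda$ which vanishes at $\lambda=0$. Hence $U_j^{\pm1}\in\mathcal{E}$ and $U_j(0)=I$. By \eqref{diag}, \eqref{D-bound}, and \eqref{jost-time},
\begin{equation}\label{link-j}
 U_j(\lambda)=W_{p_j}(0;\lambda)e^{-2i\lambda^4t_j\sigma}D_j(\lambda)W_{q_j}(0;\lambda)^{-1},\qquad|D_j(\lambda)^{\pm1}|_{\op}\le e^{4R^2},
\end{equation}
for $\lambda\in\Sigma_\kappa$, with block diagonal $D_j$. So Lemma \ref{lem-PL} applies to $U_j^{\pm1}$ with $b=2e^{4R^2}$ and $\tau=2\sup_j|t_j|$, and its conclusion is uniform in $j$. By Montel's theorem, along a subsequence $U_j^{\pm1}\to U^{\pm1}$ locally uniformly, where $U^{\pm1}\in\mathcal{E}$ and $U(0)=I$.

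Fix $\lambda\in\Sigma_\kappa$, and let $m_j$ be the solution of \eqref{riccati} for the potential $p_j$. By \eqref{m0}, \eqref{m-bounds}, and $\mathcal{R}(m_j)=0$, the sequence $m_j$ is bounded in $H^1$. Every subsequence thus has a further subsequence which converges locally uniformly. We can pass to the limit in \eqref{riccati}, because $p_j$ converges weakly and the kernel of $G_z$ decays exponentially. The limit lies in the ball of Lemma \ref{lem-riccati}, so it is the solution for $p$.

The same argument applies to $n$ and to the potentials $q_j$. Hence $W_{p_j}(0;\lambda)\to W_p(0;\lambda)$ and $W_{q_j}(0;\lambda)\to W_q(0;\lambda)$. By \eqref{link-j}, $D_j(\lambda)$ converges as well. Its limit is block diagonal and obeys the same bounds, which gives \eqref{link}.
\end{proof}

\subsection{Extension of the flow}

Bounded sequences in $L^2$ have weak limit points. By Lemmas \ref{lem-unique} and \ref{lem-exist}, for every $q\in L^2(\R)$ and $t\in\R$ there is exactly one $p$ with $q\xrightarrow{t}p$. We denote it by $\Phi_tq$, which agrees with the previous notation for $q\in\Sch(\R)$. The same lemmas show that $\Phi_{t_j}q_j\to\Phi_tq$ weakly whenever $q_j\in\Sch(\R)$, $q_j\to q$ in $L^2$, and $t_j\to t$.

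Conservation of mass for smooth solutions now gives $\|\Phi_tq\|_{L^2}\le\|q\|_{L^2}$. By the symmetry of Definition \ref{def-link}, $\Phi_{-t}\Phi_tq=q$, so the opposite inequality holds too. Thus the norms converge and the weak convergence is strong. This proves the case $k=0$ of the statement
\begin{equation}\label{convergence}
 q_j\in\Sch(\Omega),\quad q_j\to q\ \text{ in }H^k,\quad t_j\to t\qquad\Longrightarrow\qquad\Phi_{t_j}q_j\to\Phi_tq\ \text{ in }H^k .
\end{equation}

Next let $k\ge1$ on the line, or $k\ge2$ on the circle. By Lemma \ref{lem-energy}(ii), the sequence $p_j:=\Phi_{t_j}q_j$ is bounded in $H^k$. It converges in $L^2$ to a limit $p=\Phi_tq$ which depends only on $(t,q)$ and satisfies $\Phi_{-t}p=q$. On the line this has just been shown. On the circle it follows from \eqref{difference} and the uniform $H^2$ bound, which make the smooth flow Lipschitz in $(t,q)\in\R\times L^2$ on bounded subsets of $\R\times H^2$.

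By Lemma \ref{lem-energy}(i) and the weak lower semicontinuity of the norm,
\[
 E_k(p)\le\liminf_{j\to\infty}E_k(p_j)=\lim_{j\to\infty}E_k(q_j)=E_k(q).
\]
Reversing time gives $E_k(p)=E_k(q)$. Hence $\|\partial_x^kp_j\|_{L^2}\to\|\partial_x^kp\|_{L^2}$, and \eqref{convergence} holds in all cases.

Since $\Sch(\Omega)$ is dense in $H^k$, a diagonal argument deduces from \eqref{convergence} that $\Phi$ is continuous on $\R\times H^k$. The group law, the conservation of mass, and the bound of Lemma \ref{lem-energy}(ii) pass to the limit. This completes the proof of Theorem \ref{thm-main}.

\begin{remark}
If $q$ solves \eqref{dnls} on the line and $\mu\in\R$, then $p(x,t)=e^{i(\mu x-\mu^2t)}q(x-2\mu t,t)$ solves
\[
 ip_t+p_{xx}+\mu pp^*p+i(pp^*p)_x=0 .
\]
Hence the coupled modified NLS equations of \cite{HW,Mat} with equal signs are also globally well-posed in $H^k(\R)$ for every integer $k\ge0$.
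\end{remark}

\section{Blow-up for coupling constants of different signs}\label{sec-blowup}

The function in Theorem \ref{thm-blowup} is a two-soliton solution of the Gram type constructed in \cite{Mat}. Its polarization vectors are chosen on the null cone of the form $|q_1|^2-|q_2|^2$. We verify it directly. Set
\[
 g=\begin{pmatrix}e^{x+it}\\e^{2x+4it}\end{pmatrix},\qquad
 \Lambda=\begin{pmatrix}1&0\\0&2\end{pmatrix},\qquad
 Z=\frac16\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad
 H_{jk}=\frac{g_j\bar g_k}{j+k},
\]
and let $F:=\Lambda H+Z$. Then $g_x=\Lambda g$, $g_t=ig_{xx}$, and a comparison of entries gives
\begin{equation}\label{F}
 F_x=g_xg^*,\qquad F_t-iF_{xx}=-2ig_xg_x^*,\qquad F+F^*=gg^* .
\end{equation}
Moreover,
\[
 \det F=\tfrac1{18}e^{3x}\,(\cosh3x-\cos3t-3i\sin3t),
\]
which vanishes only if $x=0$ and $t\in\frac{2\pi}{3}\mathbb{Z}$. By Cramer's rule, the components of $\chi:=F^{-1}g$ are the functions \eqref{explicit}. For $-2\pi/3<t<0$ they decay exponentially in $x$ together with all derivatives, locally uniformly in $t$.

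Put $y:=F^{-1}g_x$ and $h:=g^*\chi$. Applying $\partial_x$ and $\partial_t-i\partial_x^2$ to $F\chi=g$ and using \eqref{F}, we find
\begin{equation}\label{chi}
 \chi_x=(1-h)y,\qquad\chi_t-i\chi_{xx}=2ih_xy .
\end{equation}
The last identity in \eqref{F} gives $F^*\chi=-(1-h)g$. Multiplying by $\chi^*$ yields $h=-(1-h)\bar h$, that is, $|1-h|=1$. Multiplying by $y^*$ yields $g_x^*\chi=-(1-h)y^*g$. Therefore
\[
 h_x=g_x^*\chi+g^*\chi_x=(1-h)(g^*y-y^*g).
\]
Since $g=\Lambda^{-1}Fy=(H+\Lambda^{-1}Z)y$, with $H^*=H$ and $Z^*=-Z$, we have
\[
 g^*y-y^*g=-y^*(Z\Lambda^{-1}+\Lambda^{-1}Z)y=-\tfrac32\,y^*Zy=-\tfrac32\,\chi_x^*Z\chi_x .
\]
Substituting into \eqref{chi} gives
\[
 \chi_t-i\chi_{xx}=-V\chi_x,\qquad V:=3i\chi_x^*Z\chi_x=-\Imag(\partial_x\bar\chi_1\,\partial_x\chi_2)=|q_1|^2-|q_2|^2 .
\]
After one differentiation in $x$, this is the system \eqref{vector} for $q_1$ and $q_2$.

Finally, Taylor expansion of \eqref{explicit} shows that
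\[
 \varepsilon\,\chi_1(\varepsilon X,-\varepsilon^2)\to\frac{2X}{X^2+2i}\qquad\text{as }\varepsilon\downarrow0,
\]
in $C^1$ on bounded intervals of $X$. Since $|q|^2=\frac12|\chi_x|^2$, it follows that $\|q(-\varepsilon^2)\|_{L^2}^2\ge c^2\varepsilon^{-3}$ for small $\varepsilon$ and some $c>0$. Theorem \ref{thm-blowup} is proved.

\begin{remark}
For different signs the conserved mass is the indefinite quantity $\int(|q_1|^2-|q_2|^2)dx$, which does not control the $L^2$ norm. The leading part of the singularity above points along a null vector of this form.
\end{remark}

\section{Conclusion}\label{sec-concl}

We have shown that the matrix derivative NLS equation has no mass threshold for global existence, on the line or on the circle, and that its flow on the line extends continuously to the critical space $L^2$. For the vector equation on the line, equality of the signs is necessary and sufficient for all smooth solutions to be global. Three questions are not answered here.

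First, on the circle the result is limited to $k\ge2$. The a priori estimate \eqref{main-est} holds there at the $L^2$ level, but the bound on $D_j$ in \eqref{link-j} uses the normalization of the Jost functions at spatial infinity.

Second, we have not proved that the solutions with data in $L^2(\R)$ satisfy \eqref{dnls} in the sense of distributions. In the scalar case this follows from the local smoothing estimates of \cite{HKNV}, and a matrix version of those estimates would be needed.

Third, for coupling constants of different signs it would be interesting to determine which initial data lead to blow-up, and whether the singularity always has the profile found in Section \ref{sec-blowup}.

\end{document}
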